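\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\der}{\partial}
\newcommand{\om}{\Omega}
\newcommand{\oms}{\Omega^{\sharp}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\tg}{\tilde\gamma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{H\"older stable determination of piecewise analytic conductivities with unknown interfaces from local boundary measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stability of Calder\'on's problem for piecewise analytic conductivities in dimension $n\geq2$. The subdomains are unknown curved polyhedra, and the conductivity is an unknown analytic function in each of them. We show that both depend H\"older continuously on the local Dirichlet-to-Neumann map, uniformly under natural a priori bounds. This gives a H\"older version of the uniqueness theorem of Kohn and Vogelius. The class is infinite dimensional, and Lipschitz stability fails in it.
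\end{abstract}

\section{Introduction}
This paper concerns the stable recovery of the scalar coefficient of
\begin{equation}\label{cond}
\dive(\gamma\nabla u)=0\quad\text{in }\om\subset\RR^n,\qquad n\geq2,
\end{equation}
from voltages and currents on a portion of $\der\om$, when
\[
\gamma=\sum_j\gamma_j\chi_{D_j}.
\]
The functions $\gamma_j$ are real analytic, and the domains $D_j$ are bounded by analytic faces which may meet along edges and vertices. The functions, the domains and their number are all unknown. Such a model describes, for instance, folded strata and buried bodies whose conductivity varies from point to point.

Uniqueness for analytic and piecewise analytic conductivities goes back to Kohn and Vogelius \cite{KV1,KV2}. To our knowledge, the modulus of continuity in these classes has not been identified, even when there is no interface. We prove that it is of H\"older type (Theorem \ref{main}), and that no exponent is valid for all a priori data (Proposition \ref{sharp}).

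Most of the known estimates are of two kinds. Under finite smoothness assumptions one has logarithmic stability, for conductivities \cite{A88} and for inclusions \cite{ADC}, and this cannot be improved \cite{Man,DCR}. When the unknown depends on finitely many parameters one expects Lipschitz stability. This was proved in \cite{AV} for piecewise constant conductivities on a known partition, and by Aspri, Beretta, Francini and Vessella \cite{ABFV} for an unknown polyhedral inclusion; see also \cite{Dai}. C\^arstea \cite{Car} has recently deduced H\"older stability from uniqueness in finite dimensional analytic families, by the \L ojasiewicz inequality.

Much less is known between these two regimes. The derivatives of $\gamma$ at the boundary are H\"older stable \cite{SyU,A90}, but the exponents degenerate with the order, so these estimates do not sum to a H\"older bound. Power type estimates hold for special radial perturbations \cite{DKN}, for planar classes defined by sign and decay conditions \cite{GHH}, and for the linearized planar problem \cite{GH}. The closest result we know is that of Liimatainen, Trad and Salo \cite{LTS}. For Schr\"odinger potentials with analytic difference they obtain, for the low Fourier modes, a modulus weaker than every power, and they reach a H\"older modulus under a condition stronger than analyticity. We assume that each of the two coefficients is piecewise analytic, not only their difference. In return we obtain a H\"older estimate for the whole coefficient, from local data and through unknown interfaces.

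Our strategy comes from \cite{ABFV}. There, a rough estimate first aligns the two polyhedra. The data are carried by Green's functions, along paths which avoid the edges, to interior points of the faces, where a sharper estimate is proved. Since the faces are flat, this estimate extends to edges and vertices, and the singular behaviour of solutions at those points is never needed. We follow the same scheme, with compactness as the rough step and analyticity in place of flatness.

The sharp estimate on a face requires a new argument. In \cite{ABFV} it is a lower bound for the shape derivative, which rests on the finite number of parameters. We send instead an evanescent wave of frequency $\tau\sim|\log\ep|$ against the face, where $\ep$ is the error in the data. In an analytic medium the reflected wave can be computed up to $e^{-c\tau}$, which is a power of $\ep$. Its phase locates the face. The Borel transform of its amplitude gives Cauchy data for a system of Cauchy--Kovalevskaya type, whose solution contains the conductivity behind the face.

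Several tools in this argument are known. We use the analytic WKB construction \cite{Sj} and Nagumo's norms \cite{Wal}. Encoding the high frequency expansion in a Laplace transform, and continuing it in depth, is the idea of Simon's $A$-function \cite{Sim}; Romanov \cite{Rom} applied Cauchy--Kovalevskaya arguments to hyperbolic inverse problems. For the linearized Calder\'on problem in an analytic background see \cite{SjU,BLU}.

The paper is organized as follows. Section \ref{s2} contains the assumptions and the statements, and Section \ref{s3} the geometric results. In Section \ref{s4} we propagate the data into the region where the two conductivities are known to be close. In Section \ref{s5} we show how to cross an interface, and in Section \ref{s6} we prove Theorem \ref{main}. Two proofs are deferred to the appendix.

\section*{Notation}
We write $x=(x',x_n)$, and $B_r(x)$ for a ball of $\RR^n$. The Hausdorff distance is $d_H$, the Lebesgue measure of $E$ is $|E|$, and $\triangle$ is the symmetric difference. On $\CC^n$ we use the bilinear product $z\cdot w=\sum z_iw_i$. The \emph{complex $r$-neighborhood} of $E\subset\RR^n$ is $\{z\in\CC^n: dist(z,E)<r\}$. A sequence of functions \emph{converges analytically} near a set if its terms extend holomorphically to a fixed complex neighborhood of the set and converge uniformly there.

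\section{Assumptions and main result}\label{s2}
\subsection{Assumptions on the domain and on the conductivity}
Let $\om\subset\RR^n$ be a bounded Lipschitz domain, and let $\Sigma\subset\der\om$ be a nonempty open portion which is a real analytic hypersurface. Fix $r_0,\kappa_0>0$ and $M_0\geq1$. Fix also a finite family $\mathcal K$ of polyhedral cones $K=\{y_n>g(y')\}$, where $g$ is continuous, piecewise linear and positively homogeneous.

\begin{definition}\label{cell}
A nonempty connected open set $D\subset\om$ is a \emph{cell} if, for every $x\in\der D$, one of the following holds:
\begin{enumerate}
\item[(i)] $D\cap B_{r_0}(x)=\om\cap B_{r_0}(x)$;
\item[(ii)] $D\cap B_{r_0}(x)=\Psi^{-1}(K)$, where $K\in\mathcal K$ and $\Psi:B_{r_0}(x)\to\RR^n$ satisfies $|\Psi(y)-\Psi(z)|\geq|y-z|/M_0$ and has a holomorphic extension, bounded by $M_0$, to the complex $r_0$-neighborhood of $x$.
\end{enumerate}
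\end{definition}

We say that $\gamma=\sum_j\gamma_j\chi_{D_j}$ belongs to $\mathfrak A$ if it has the following properties.
\begin{description}
\item[Partition:] the $D_j$ are finitely many disjoint cells whose closures cover $\overline\om$.
\item[Ellipticity:] $M_0^{-1}\leq\gamma_j\leq M_0$ in $D_j$.
\item[Analyticity:] $\gamma_j$ has a holomorphic extension, bounded by $M_0$, to the complex $r_0$-neighborhood of $D_j$.
\end{description}
An interface across which $\gamma$ is analytic cannot be detected. When the cells are unknown we therefore add one more condition.
\begin{description}
\item[Visibility:] if $i\neq j$ and $\der D_i$ coincides with $\der D_j$ near a point $x\in\der D_i\cap\om$, then
\begin{equation}\label{vis}
\sup_{B_{r_0/2}(x)}|\gamma_i-\gamma_j|\geq\kappa_0 .
\end{equation}
\end{description}
The \emph{a priori data} are $\om,\Sigma,\mathcal K,r_0,M_0,\kappa_0$.

\begin{remark}
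The class contains analytic conductivities (one cell), nested analytic inclusions, analytic deformations of Lipschitz polyhedra, and partitions with junctions. Condition \eqref{vis} involves no sign and does not require a jump. It allows $\gamma$ and any finite number of its derivatives to be continuous across an interface.
\end{remark}

\subsection{The local Dirichlet to Neumann map}
Let $H^{1/2}_{co}(\Sigma)$ be the space of functions in $H^{1/2}(\der\om)$ with support in $\Sigma$. For $f,g$ in this space we set
\[
\langle\Lambda^\Sigma_\gamma f,g\rangle=\int_\om\gamma\nabla u\cdot\nabla v\,dx,
\]
where $u\in H^1(\om)$ solves \eqref{cond} with trace $f$, and $v\in H^1(\om)$ has trace $g$. The norm of operators from $H^{1/2}_{co}(\Sigma)$ to its dual is denoted by $\|\cdot\|_\star$.

\subsection{The main result}
If $\gamma,\tg\in\mathfrak A$ have the same number of cells, let
\[
\mathbf d(\gamma,\tg)=\min\max_j\Big\{d_H(\der D_j,\der\tilde D_j)+|D_j\triangle\tilde D_j|+\|\gamma_j-\tg_j\|_{L^\infty(D_j\cap\tilde D_j)}\Big\},
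\]
where the minimum is over the numberings of the cells. Otherwise let $\mathbf d(\gamma,\tg)=1$. The number of cells is bounded, by \eqref{dens} below, so $\|\gamma-\tg\|_{L^1(\om)}\leq C\mathbf d(\gamma,\tg)$.

\begin{theorem}\label{main}
There exist $C,\alpha>0$, depending only on the a priori data, such that
\begin{equation}\label{est}
\mathbf d(\gamma,\tg)\leq C\,\|\Lambda^\Sigma_\gamma-\Lambda^\Sigma_{\tg}\|_\star^{\alpha}
\end{equation}
for all $\gamma,\tg\in\mathfrak A$ satisfying \eqref{vis}. If $\gamma$ and $\tg$ have the same cells, \eqref{vis} is not needed.
\end{theorem}

Since the proof uses compactness, it does not give explicit values of $C$ and $\alpha$. The type of the estimate is optimal, even when the cells are known.

\begin{proposition}\label{sharp}
Let $\om=B_1(0)$ and $\Sigma=\der\om$. For every $\alpha>0$ there are $\mathcal K,r_0,M_0,\kappa_0$ for which \eqref{est} fails for every $C$, among conductivities with two fixed cells.
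\end{proposition}

Theorem \ref{main} is proved in Section \ref{s6}. We compare two sequences of conductivities, in four steps.
\begin{enumerate}
\item We pass to the limit in the two partitions and discard a set, containing the edges, which does not disconnect $\om$ (Lemmas \ref{limit} and \ref{regular}).
\item Where the conductivities are H\"older close along a path from $\Sigma$, so are their Green operators (Proposition \ref{green}).
\item If this holds on one side of a face, then the faces and the conductivities on the other side are H\"older close (Proposition \ref{cross}).
\item The estimates on the faces extend to the whole cells (Proposition \ref{faces}).
\end{enumerate}

\section{Some geometric results on cells}\label{s3}
In Sections \ref{s3}--\ref{s6} we fix two sequences $\gamma_m,\tg_m\in\mathfrak A$ and numbers $\ep_m$ with
\begin{equation}\label{eps}
\|\Lambda^\Sigma_{\gamma_m}-\Lambda^\Sigma_{\tg_m}\|_\star\leq\ep_m,\qquad 0<\ep_m\to0 .
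\end{equation}
The index $m$ always refers to these sequences. All statements are meant for large $m$, with constants and neighborhoods independent of $m$.

\subsection{Negligible sequences}
A numerical sequence is \emph{negligible} if it is $O(\ep_m^\alpha)$ for some $\alpha>0$. For functions we refer to the supremum norm, unless another norm is indicated. A bounded sequence which is not negligible has a subsequence of modulus $\ep_m^{o(1)}$.

We recall the stability of analytic continuation, a consequence of the two constants theorem (see also \cite{Ves}). Let $\mathcal O\subset\CC^d$ be a connected open set, $E\Subset\mathcal O\cap\RR^d$ a real ball and $\mathcal O'\Subset\mathcal O$. There are $C$ and $\theta\in(0,1)$ such that every bounded holomorphic $F$ satisfies
\begin{equation}\label{ac}
\sup_{\mathcal O'}|F|\leq C\|F\|_{L^1(E)}^\theta\big(\sup_{\mathcal O}|F|\big)^{1-\theta}.
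\end{equation}
Thus, if $|F_m|\leq C\ep_m^{-o(1)}$ in $\mathcal O$ and $F_m$ is negligible in $L^1(E)$, then $F_m$ is negligible on compact subsets of $\mathcal O$, together with each of its derivatives.

\subsection{Limit partitions}
Definition \ref{cell} gives, for every cell $D$,
\begin{equation}\label{dens}
\min\{|B_s(x)\cap D|,\,|B_s(x)\setminus\overline D|\}\geq cs^n,\qquad x\in\der D,\quad 0<s\leq r_0 .
\end{equation}

\begin{lemma}\label{limit}
After passing to a subsequence, the number of cells of $\gamma_m$ is constant, and each cell $D_m$ has a limit $D$ with the following properties.
\begin{enumerate}
\item[(a)] $\der D_m\to\der D$ in the Hausdorff distance, and $\chi_{D_m}\to\chi_D$ locally uniformly off $\der D$.
\item[(b)] $\der D$ is covered by finitely many balls. In each of them either $D_m=D=\om$, or $D_m=\Psi_m^{-1}(K)$ and $D=\Psi^{-1}(K)$, where $K$ is fixed and $\Psi_m$ converges analytically to a diffeomorphism $\Psi$.
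\item[(c)] The analytic piece of $\gamma_m$ on $D_m$ converges analytically near $\overline D$.
\end{enumerate}
The limit cells are open, connected and disjoint, and their closures cover $\overline\om$.
\end{lemma}
\begin{proof}
By \eqref{dens} the number of cells is bounded. We may assume that $\der D_m$ converges to a compact set $Z$. On a compact connected subset of $\RR^n\setminus Z$ the function $\chi_{D_m}$ is constant for large $m$. A diagonal argument gives a locally uniform limit $\chi_D$ off $Z$.

Cover $Z$ by finitely many balls $B_{r_0/2}(z)$, $z\in Z$, and apply Definition \ref{cell} at points of $\der D_m$ tending to their centers. Since $\mathcal K$ is finite, Montel's theorem gives (b), and hence $Z=\der D$. It also gives (c).

By (b), $D$ is locally connected at its boundary points. So it has finitely many components, and these have disjoint closures. The connected set $D_m$ meets all of them and lies in an arbitrarily small neighborhood of $D$. Hence $D$ is connected. The remaining assertions follow from (a).
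\end{proof}

We assume from now on that both sequences are as in Lemma \ref{limit}. Let $J$ and $\tilde J$ be the parts in $\om$ of the boundaries of their limit cells, and let $S=J\cup\tilde J$.

A point $p\in S$ is \emph{regular} if the following holds near $p$, in suitable orthonormal coordinates with origin at $p$. The set $S$ is an analytic graph $\{x_n=\psi_\infty(x')\}$ with $\nabla\psi_\infty(0)=0$. If $p\in J$, exactly two cells of $\gamma_m$ are present, and they are separated by a graph $\{x_n=\psi_m(x')\}$ with $\psi_m\to\psi_\infty$ analytically. If $p\in\tilde J$, the same holds for $\tg_m$, with a function $\tilde\psi_m$.

\begin{lemma}\label{regular}
The set $S_*$ of points of $S$ which are not regular is closed in $\om$, and $\mathcal H^{n-1}(S_*)=0$.
\end{lemma}
\begin{proof}
Regularity is an open condition. The set $S$ is covered by finitely many analytic hypersurfaces, namely the preimages under the limit charts of the hyperplanes which bound the cones. Remove the preimages of the edges of the cones, and the points where two of these hypersurfaces meet without coinciding locally. By analyticity we have removed an $\mathcal H^{n-1}$-null set.

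Near a remaining point $p$, each limit cell which touches $p$ occupies one side of one and the same hypersurface. If $p\in J$, exactly two limit cells of the first partition touch $p$. By Lemma \ref{limit}, the corresponding cells of $\gamma_m$ are bounded near $p$ by analytically convergent graphs, and no other cell is present. The two graphs coincide because the cells form a partition. The same applies to $\tg_m$.
\end{proof}

\subsection{Estimating the distance between cells from their faces}
\begin{proposition}\label{faces}
Let $D_m$ and $\tilde D_m$ be cells of $\gamma_m$ and $\tg_m$ with the same limit $D$. Assume that $\psi_m-\tilde\psi_m$ is negligible near every regular point of $\der D\cap\om$. Then $|D_m\triangle\tilde D_m|$ and $d_H(\der D_m,\der\tilde D_m)$ are negligible.
\end{proposition}
\begin{proof}
If $x\in\der D_m$ and $B_s(x)$ does not meet $\der\tilde D_m$, with $s\leq r_0$, then $|D_m\triangle\tilde D_m|\geq cs^n$ by \eqref{dens}. The same holds with the cells exchanged. It therefore suffices to estimate the measure of $D_m\triangle\tilde D_m$ near each $x_0\in\der D$.

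If $D=\om$ near $x_0$, no other limit cell touches $x_0$, and $D_m=\om=\tilde D_m$ near $x_0$. Otherwise we have charts $\Psi_m\to\Psi$ and $\tilde\Psi_m\to\tilde\Psi$ at $x_0$, with cones $K$ and $\tilde K$.

Let $\{\ell_i=0\}$ be the distinct hyperplanes which contain open pieces of $\der K$ arbitrarily close to $\Psi(x_0)$. They divide $\RR^n$ into open convex cones with vertex $\Psi(x_0)$, labelled by the signs of the $\ell_i$. Near $\Psi(x_0)$, the set $K$ is a union of some of these cones, up to a null set. Let $\mathcal A$ be the set of their labels, and let $f_{i,m}=\ell_i\circ\Psi_m$ and $f_i=\ell_i\circ\Psi$. Near $x_0$, and off the zeros of the $f_{i,m}$,
\[
D_m=\{x:(\operatorname{sign}f_{i,m}(x))_i\in\mathcal A\}.
\]
Define $\tilde f_{i,m}$, $\tilde f_i$ and $\tilde{\mathcal A}$ in the same way.

The hypersurface $\{f_i=0\}$ contains open pieces of $\der D$ arbitrarily close to $x_0$. Some $\tilde f_k$ vanishes on an open subset of such a piece, and hence on $\{f_i=0\}$ near $x_0$. By symmetry, after renumbering and changing signs, $f_i$ and $\tilde f_i$ have the same sign near $x_0$ for every $i$. Then $\mathcal A=\tilde{\mathcal A}$, because both consist of the sign vectors without zero entries which occur in $D$ arbitrarily close to $x_0$. Consequently, near $x_0$,
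\begin{equation}\label{signs}
D_m\triangle\tilde D_m\subset\bigcup_i\{f_{i,m}\tilde f_{i,m}\leq0\}.
\end{equation}

Fix $i$. Near $x_0$ the zero sets of $f_{i,m}$ and $\tilde f_{i,m}$ are graphs of analytically convergent functions over a fixed ball. Consider the points $q$ of the limit graph which lie on $\der D$ and at which no other $f_k$ vanishes. They form a nonempty open subset of this graph, and near each of them the two zero sets are $\der D_m$ and $\der\tilde D_m$. If some such $q$ lies in $\om$, we can choose it regular, and the two graphs differ negligibly near $q$. If not, then $D=\om$ near $q$, and the two graphs coincide there. In both cases \eqref{ac} shows that they differ negligibly near $x_0$. The conclusion follows from \eqref{signs}.
\end{proof}

\section{Propagating the data to the interior}\label{s4}
\subsection{On some properties of the Green operator}
The boundaries of the limit cells cover $\Sigma$, so one of them contains an open piece of $\Sigma$. Near an interior point of this piece that cell coincides with $\om$. Repeating the argument for the second partition, we find a small ball $B_0$, centered on $\Sigma$, such that $\overline{B_0}\cap\der\om\subset\Sigma$ and $B_0\cap S=\emptyset$.

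As in \cite{AV,ABFV}, we enlarge the domain. Let $\oms=\om\cup B_0$ and $\om_0=B_0\setminus\overline\om$, and extend the conductivities by $1$ to $\om_0$. Near each point of $\Sigma\cap B_0$ the two extended conductivities have the single common interface $\Sigma$. The set
\[
\mathcal R=\oms\setminus S_*
\]
is open. It is connected, since a closed $\mathcal H^{n-1}$-null set does not disconnect a domain.

For a conductivity $\sigma$ and $f\in L^2(\oms)$, let $G_\sigma f\in H^1_0(\oms)$ solve $-\dive(\sigma\nabla u)=f$. The operator $G_\sigma$ is self-adjoint in $L^2(\oms)$. We write $G_m=G_{\gamma_m}$ and $\tilde G_m=G_{\tg_m}$. If $f,g$ vanish outside $\om_0$, then $u=G_mf$ and $v=\tilde G_mg$ solve the homogeneous equations in $\om$, with traces in $H^{1/2}_{co}(\Sigma)$, and
\[
\int g\,(G_m-\tilde G_m)f=\int_\om(\tg_m-\gamma_m)\nabla u\cdot\nabla v=\langle(\Lambda^\Sigma_{\tg_m}-\Lambda^\Sigma_{\gamma_m})u,v\rangle .
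\]
Hence
\begin{equation}\label{start}
\|G_m-\tilde G_m\|_{L^2(\om_0)\to L^2(\om_0)}\leq C\ep_m .
\end{equation}

We use two known estimates. The first is Meyers' theorem \cite{Mey}: for $U\Subset\oms$ there are $q>2$ and $C$, depending on $\sigma$ only through its ellipticity bounds, such that $\|\nabla G_\sigma f\|_{L^q(U)}\leq C\|f\|_{L^2}$. By H\"older's inequality, for some $\theta>0$,
\begin{equation}\label{meyers}
\|(\sigma-\sigma')\nabla G_\sigma f\|_{L^2(U)}\leq C\|\sigma-\sigma'\|^\theta_{L^1(U)}\|f\|_{L^2}.
\end{equation}
In particular, a modification of the conductivity inside $U$ which is negligible in $L^1$, and preserves uniform ellipticity, changes the Green operator negligibly.

The second is the propagation of smallness across an interface \cite{CW}, based on \cite{FLVW}. Let $B'\Subset B$ be concentric balls centered on $\{x_n=0\}$, and let $B''\subset B'\setminus\{x_n=0\}$ be a ball. Let $A$ be a real symmetric uniformly elliptic matrix, Lipschitz on each side of $\{x_n=0\}$. If $\dive(A\nabla v)=0$ in $B$, then
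\begin{equation}\label{three}
\|v\|_{L^2(B')}\leq C\|v\|_{L^2(B'')}^\theta\|v\|_{L^2(B)}^{1-\theta},
\end{equation}
where $C$ and $\theta\in(0,1)$ depend only on the balls and on the bounds for $A$. After flattening the interface, if there is one, \eqref{three} applies to $\gamma_m$ near every point of $\mathcal R$, uniformly in $m$.

\subsection{Estimating the difference of the Green operators}
Consider the open set of points of $\mathcal R$ near which $\gamma_m-\tg_m$ is negligible in $L^1$. Let $\mathcal W$ be its connected component containing $\om_0$.

\begin{proposition}\label{green}
For every $U\Subset\mathcal W$, the norm $\|G_m-\tilde G_m\|_{L^2(U)\to L^2(U)}$ is negligible.
\end{proposition}
\begin{proof}
Let $f_m$ be bounded in $L^2(\oms)$ and let $w_m=(G_m-\tilde G_m)f_m$. We claim that if $w_m$ is negligible in $L^2(\om_0)$, then it is negligible in $L^2(U)$. We have
\[
\dive(\gamma_m\nabla w_m)=\dive\big((\tg_m-\gamma_m)\nabla\tilde G_mf_m\big).
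\]
In a small ball $B\Subset\mathcal W$, the solution of this equation which belongs to $H^1_0(B)$ is negligible in $H^1$, by \eqref{meyers}. Subtract it from $w_m$ and apply \eqref{three}. We see that each point of $\mathcal W$ has a neighborhood $V$ such that, if $w_m$ is negligible in $L^2$ of some ball in $V$, then it is negligible in $L^2(V)$. The claim follows because $\mathcal W$ is connected and $\overline U$ is compact.

By \eqref{start}, the claim applies to every bounded sequence in $L^2(\om_0)$. So the norm of $G_m-\tilde G_m$ from $L^2(\om_0)$ to $L^2(U)$ is negligible. By self-adjointness, so is its norm from $L^2(U)$ to $L^2(\om_0)$. The claim therefore applies to every bounded sequence in $L^2(U)$.
\end{proof}

\section{On the reflection of evanescent waves at an analytic interface}\label{s5}
A \emph{configuration} is a sequence of triples $(\psi_m,\gamma_m^+,\gamma_m^-)$ of real analytic functions which converges analytically near the origin to a triple $(\psi_\infty,\gamma_\infty^+,\gamma_\infty^-)$ with
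\[
\psi_\infty(0)=0,\qquad\nabla\psi_\infty(0)=0,\qquad\gamma^\pm_\infty(0)>0.
\]
It represents the conductivity equal to $\gamma_m^+$ above, and to $\gamma_m^-$ below, the graph $\Gamma_m=\{x_n=\psi_m(x')\}$. In the first two subsections all variables are complex, the value $m=\infty$ is allowed, and we usually omit $m$. We set $\der_\nu=\der_n-\nabla\psi\cdot\nabla_{x'}$.

\subsection{Construction of the waves}
Let $\ph$ be the holomorphic solution near $0$ of
\[
\nabla\ph\cdot\nabla\ph=0,\qquad\ph(x',\psi_\infty(x'))=ix_1-x'\cdot x',\qquad\der_n\ph(0)=1.
\]
It does not depend on $m$. The reflected phase $\ph^r=\ph^r_m$ is defined by
\[
\nabla\ph^r\cdot\nabla\ph^r=0,\qquad\ph^r=\ph\ \text{ and }\ \der_\nu\ph^r=-\der_\nu\ph\ \text{ on }\Gamma_m .
\]
These Cauchy problems are noncharacteristic. The method of characteristics solves them in a fixed neighborhood of $0$, and shows that $\ph^r_m\to\ph^r_\infty$ analytically.

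For an analytic conductivity $\sigma$ and a phase $\phi$ with $\nabla\phi\cdot\nabla\phi=0$, we have
\begin{equation}\label{conj}
\dive\big(\sigma\nabla(e^{\tau\phi}w)\big)=\sigma e^{\tau\phi}(\tau T+L)w,
\end{equation}
where $L=\Delta+\nabla\log\sigma\cdot\nabla$ and $T=2\nabla\phi\cdot\nabla+(L\phi)$. A formal series $\sum_{j\geq0}w_j\tau^{-j}$ is an \emph{amplitude} for $(\sigma,\phi)$ if
\begin{equation}\label{transport}
Tw_j+Lw_{j-1}=0\quad\text{for }j\geq0,\qquad w_{-1}=0 .
\end{equation}

The incident amplitude $(a_j)$ is the amplitude for $(\gamma^+,\ph)$ with $a_0=1$ and $a_j=0$, $j\geq1$, on $\{x_n=0\}$. The reflected amplitude $(b_j)$, for $(\gamma^+,\ph^r)$, and the transmitted amplitude $(c_j)$, for $(\gamma^-,\ph)$, are defined by the following conditions on $\Gamma$:
\begin{equation}\label{trans}
\begin{gathered}
a_j+b_j=c_j,\\
\gamma^+\big[\der_\nu\ph\,(a_j-b_j)+\der_\nu(a_{j-1}+b_{j-1})\big]=\gamma^-\big[\der_\nu\ph\,c_j+\der_\nu c_{j-1}\big].
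\end{gathered}
\end{equation}
Since $(\gamma^++\gamma^-)\der_\nu\ph\neq0$, these conditions determine $b_j$ and $c_j$ on $\Gamma$ recursively. In particular $c_0=2\gamma^+a_0/(\gamma^++\gamma^-)$ on $\Gamma$, so $c_0$ is bounded away from zero near the origin. The next lemma is proved in the appendix.

\begin{lemma}\label{symbols}
There are $M\geq1$ and a complex ball $\mathcal U$ centered at $0$ in which the amplitudes are holomorphic and
\[
|a_j|+|b_j|+|c_j|\leq M^{j+1}j!\qquad\text{for all }j\geq0 .
\]
For each $j$, $b_{j,m}\to b_{j,\infty}$ uniformly in $\mathcal U$.
\end{lemma}

Thus the Borel transform
\[
\mathbf b(x,t)=\sum_{j\geq0}b_j(x)\frac{t^j}{j!}
\]
is holomorphic and bounded for $x\in\mathcal U$ and $|t|<1/(2M)$. We define $\mathbf a$ and $\mathbf c$ in the same way.

\subsection{Lipschitz dependence of the conductivity on the reflected amplitude}
\begin{proposition}\label{lip}
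Consider two configurations $(\psi,\gamma^+,\gamma^-)$ and $(\psi,\gamma^+,\tg^-)$. For every small neighborhood $\mathcal O$ of $0$ in $\CC^{n+1}$ there are $C$ and a neighborhood $\mathcal O'$ of $0$ in $\CC^n$ such that
\[
\sup_{\mathcal O'}|\gamma^--\tg^-|\leq C\sup_{\mathcal O}|\mathbf b-\tilde{\mathbf b}| .
\]
In particular, if all the $b_{j,\infty}$ vanish identically, then $\gamma_\infty^-\equiv\gamma_\infty^+$.
\end{proposition}
\begin{proof}
The two configurations have the same phases and the same incident amplitude. Let $\omega=\sup_{\mathcal O}|\mathbf b-\tilde{\mathbf b}|$, $E=\mathbf c-\tilde{\mathbf c}$ and $E_0=E|_{t=0}=c_0-\tilde c_0$. We shrink the neighborhoods finitely many times, so that bounds by $O(\omega)$ can be differentiated.

\emph{Step 1: the Cauchy data of $E$.} On $\Gamma$ we have $E=\mathbf b-\tilde{\mathbf b}$. By \eqref{trans} with $j=0$ we also have $\gamma^-=\gamma^+(a_0-b_0)/c_0$, so $\gamma^--\tg^-=O(\omega)$ on $\Gamma$. Multiply the second condition in \eqref{trans} by $t^{j-1}/(j-1)!$ and sum over $j\geq1$. This gives
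\[
\gamma^+\big[\der_\nu\ph\,\der_t(\mathbf a-\mathbf b)+\der_\nu(\mathbf a+\mathbf b)\big]=\gamma^-\big[\der_\nu\ph\,\der_t\mathbf c+\der_\nu\mathbf c\big]\quad\text{on }\Gamma .
\]
Subtracting the same identity for $\tg^-$, we obtain $\der_\nu E=O(\omega)$. Hence $E$ and all its first derivatives are $O(\omega)$ on $\Gamma$.

\emph{Step 2: a closed equation for $E$.} The equation $Tc_0=0$ reads
\[
\nabla\ph\cdot\nabla\log(\gamma^-c_0^2)=-\Delta\ph .
\]
The right-hand side is the same for both configurations. So the quotient of $\gamma^-c_0^2$ and $\tg^-\tilde c_0^2$ is constant along the complex integral curves of $\nabla\ph$, which are transversal to $\Gamma$. By Step 1,
\begin{equation}\label{quot}
\frac{\gamma^-c_0^2}{\tg^-\tilde c_0^2}=1+O(\omega)\quad\text{near }0 .
\end{equation}
Taking logarithmic derivatives, we find
\begin{equation}\label{grad}
\nabla\log\frac{\gamma^-}{\tg^-}=-\frac{2\nabla E_0}{c_0}+\frac{2E_0\nabla\tilde c_0}{c_0\tilde c_0}+O(\omega).
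\end{equation}
Equations \eqref{transport} with $j\geq1$ give $(\der_tT+L)\mathbf c=0$, where $T$ and $L$ correspond to $(\gamma^-,\ph)$. Subtracting the equation for $\tilde{\mathbf c}$, we get
\begin{equation}\label{eqE}
(\der_tT+L)E=-\nabla\log\frac{\gamma^-}{\tg^-}\cdot\big(\nabla\tilde{\mathbf c}+\der_t\tilde{\mathbf c}\,\nabla\ph\big).
\end{equation}
By \eqref{grad}, the right-hand side is linear in $E_0$ and $\nabla E_0$, up to $O(\omega)$.

\emph{Step 3: the estimate.} Use the coordinates $y=(x',x_n-\psi(x'))$. The coefficient of $\der_{y_n}^2E$ in \eqref{eqE} is $1+\nabla\psi\cdot\nabla\psi\neq0$. Hence $V=(E,\nabla_yE,\der_tE)$ solves a system
\[
\der_{y_n}V=\sum_{i<n}A_i\der_{y_i}V+A_n\der_tV+A'V+A''V|_{t=0}+O(\omega)
\]
with uniformly bounded holomorphic coefficients, and $V=O(\omega)$ on $\{y_n=0\}$. For a small fixed $R\leq1$ and for $\lambda\geq1$, let
\[
d=R-\sum_{i<n}|y_i|-|t|-\lambda|y_n|,\qquad\|V\|=\sup_{d>0}d\,|V|<\infty .
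\]
Cauchy's estimate on discs of radius $d/2$ bounds $\der_tV$ and $\der_{y_i}V$, $i<n$, by $4\|V\|d^{-2}$. Setting $t=0$ does not decrease $d$, so both $V$ and $V|_{t=0}$ are bounded by $\|V\|/d$. Thus $|\der_{y_n}V|\leq C\|V\|d^{-2}+C\omega$. Integrating along the segment from $0$ to $y_n$, we obtain
\[
\|V\|\leq C\omega+\frac C\lambda\|V\|,
\]
with $C$ independent of $\lambda$. For large $\lambda$ this gives $\|V\|\leq C\omega$. Since $\psi_m(0)\to0$, we have $E_0=O(\omega)$ in a fixed neighborhood of $x=0$, and the estimate follows from \eqref{quot}.

For the last assertion take $\tg^-=\gamma^+$, for which $\tilde b_j=0$ and $\tilde c_j=a_j$.
\end{proof}

\subsection{Crossing an interface}
\begin{proposition}\label{cross}
Suppose that, in a ball $B\Subset\oms$ centered at $0$, the conductivities $\gamma_m$ and $\tg_m$ are represented by configurations $(\psi_m,\gamma_m^+,\gamma_m^-)$ and $(\tilde\psi_m,\tg_m^+,\tg_m^-)$ with $\psi_\infty=\tilde\psi_\infty$. Suppose also that
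\[
B^+=\{x\in B:x_n>\psi_\infty(x')\}\subset\mathcal W.
\]
Then $\gamma_m^+-\tg_m^+$ is negligible near $0$. Moreover:
\begin{enumerate}
\item[(a)] if $\gamma_\infty^+\not\equiv\gamma_\infty^-$ and $\tg_\infty^+\not\equiv\tg_\infty^-$, then $\psi_m-\tilde\psi_m$ is negligible near $0$;
\item[(b)] if $\psi_m-\tilde\psi_m$ is negligible near $0$, then so is $\gamma_m^--\tg_m^-$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first assertion follows from the definition of $\mathcal W$ and from \eqref{ac}. Shrink $B$, and modify $\tg_m$ inside $B$ by replacing $\tg_m^+$ with $\gamma_m^+$. In case (b), replace also $\tilde\psi_m$ with $\psi_m$. These changes are negligible in $L^1$ and do not affect the limit configuration. By \eqref{meyers} and Proposition \ref{green}, it remains true that
\begin{equation}\label{hyp}
\|G_m-\tilde G_m\|_{L^2(U)\to L^2(U)}\text{ is negligible for every }U\Subset B^+.
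\end{equation}
The incident amplitudes now coincide. We choose $M$ and $\mathcal U$ as in Lemma \ref{symbols} for both configurations, and so that
\[
h_m=\ph_m^r-\tilde\ph_m^r\to0\quad\text{uniformly in }\mathcal U.
\]
In case (b) we have $h_m=0$.

\emph{Step 1: approximate solutions.} Let $H=4M$. For an integer $N\geq1$ and $\tau\in[HN,2HN]$, let $a=\sum_{j\leq N}a_j\tau^{-j}$, and define $b$ and $c$ likewise. Lemma \ref{symbols} gives
\begin{equation}\label{terms}
(|a_j|+|b_j|+|c_j|)(HN)^{-j}\leq M4^{-j}\quad\text{in }\mathcal U,\qquad j\leq N.
\end{equation}
For real $x$ put $s=x_n-\psi_\infty(x')$. By the definition of the phases,
\begin{equation}\label{re}
\operatorname{Re}\ph=\mu s-|x'|^2,\qquad\operatorname{Re}\ph^r_\infty=-\mu^rs-|x'|^2,
\end{equation}
where the functions $\mu$ and $\mu^r$ are $1+O(|x|)$. Fix $\varrho\in(0,1)$ such that $Q=\{|x'|<\varrho,\ |s|<\varrho\}\Subset B\cap\mathcal U$ and $1/2\leq\mu,\mu^r\leq2$ in $Q$. Set
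\[
\eta=\min\Big\{\frac1{2H},\frac{\varrho^2}4\Big\},\qquad\delta=\frac\eta{20}.
\]
Let $\chi\in C_c^\infty(Q)$ equal $1$ where $|x'|,|s|\leq\varrho/2$. Let $\zeta=\zeta(s)$ be smooth, equal to $1$ for $s\leq\delta$ and to $0$ for $s\geq2\delta$. Define
\[
u=\begin{cases}\chi\,\big(\zeta e^{\tau\ph}a+e^{\tau\ph^r_m}b\big)&\text{above }\Gamma_m,\\ \chi\,e^{\tau\ph}c&\text{below }\Gamma_m.\end{cases}
\]
Since $\zeta=1$ near $\Gamma_m$, the first condition in \eqref{trans} shows that $u\in H^1_0(\oms)$. We write $-\dive(\gamma_m\nabla u)=f+g$, where
\[
f=-\chi\big[\dive\big(\gamma_m^+\nabla(\zeta e^{\tau\ph}a)\big)-\zeta\dive\big(\gamma_m^+\nabla(e^{\tau\ph}a)\big)\big].
\]
The function $f$ vanishes outside the fixed set $U=Q\cap\{\delta<s<2\delta\}\Subset B^+$, and $\|f\|_{L^2}\leq C\tau e^{4\delta\tau}$.

By \eqref{conj}--\eqref{trans}, the remainder $g$ consists of three kinds of terms:
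\begin{itemize}
\item volume terms containing $\tau^{-N}La_N$, $\tau^{-N}Lb_N$ or $\tau^{-N}Lc_N$;
\item a layer on $\Gamma_m$ whose density is, up to a bounded factor,
\[
\chi\,\tau^{-N}e^{\tau\ph}\big[\gamma_m^+\der_\nu(a_N+b_N)-\gamma_m^-\der_\nu c_N\big];
\]
\item terms containing $\nabla\chi$.
\end{itemize}
By \eqref{re}, each phase has real part at most $4\delta$ on the set where it occurs in $u$, and at most $4\delta-\varrho^2/4$ on the part of this set where $\nabla\chi\neq0$. By \eqref{terms} and Cauchy's estimates, the amplitudes in the terms of the first two kinds are $O(4^{-N})$, and $4^{-N}\leq e^{-\tau/(2H)}$. Therefore
\begin{equation}\label{quasi}
\|u-G_mf\|_{L^2(\oms)}\leq C\|g\|_{H^{-1}(\oms)}\leq C\tau e^{(4\delta-\eta)\tau}.
\end{equation}
The same construction for $\tg_m$ gives a function $\tilde u$ with the \emph{same} source $f$.

\emph{Step 2: comparison of the reflected waves.} Fix a ball $U_0\subset U\cap\{|x'|^2<\delta\}$. In $U_0$ we have
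\[
u-\tilde u=e^{\tau\ph^r_m}b-e^{\tau\tilde\ph^r_m}\tilde b,\qquad\operatorname{Re}\tilde\ph^r_m\geq-6\delta.
\]
By \eqref{hyp} and \eqref{quasi} there is $\alpha_0>0$ such that
\[
\|e^{\tau h_m}b-\tilde b\|_{L^2(U_0)}\leq C\tau\big(e^{-\eta\tau/2}+\ep_m^{\alpha_0}e^{\eta\tau/2}\big),
\]
with $C$ independent of $m$, $N$ and $\tau$. We now choose
\[
N=N_m=\Big\lfloor\frac{\alpha_0}{2\eta H}\log\frac1{\ep_m}\Big\rfloor .
\]
Then the right-hand side is negligible, uniformly for $\tau\in[HN,2HN]$.

Write $\tau=HN/z$, and set
\[
P(x,z)=\sum_{j\leq N}P_j(x)z^j,\qquad P_j=(HN)^{-j}b_j,\qquad\kappa=HNh_m .
\]
Define $\tilde P$ in the same way, and let
\[
F(x,z)=e^{\kappa(x)/z}P(x,z)-\tilde P(x,z).
\]
This function is holomorphic in $\mathcal U\times\{1/4<|z|<2\}$. By \eqref{terms}, $P$ and $\tilde P$ are uniformly bounded there. Since $h_m\to0$, we have $\kappa=o(\log(1/\ep_m))$, and so $|F|\leq C\ep_m^{-o(1)}$. We have just shown that $F$ is negligible in $L^2(U_0\times[1/2,1])$. By \eqref{ac},
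\begin{equation}\label{F}
F\text{ and }\der_zF\text{ are negligible on }\mathcal U'\times\{|z|=1\},\text{ for every }\mathcal U'\Subset\mathcal U .
\end{equation}

\emph{Step 3: proof of (a).} A direct computation gives
\[
z^2P\,\der_zF-(z^2\der_zP-\kappa P)F=z^2(\tilde P\,\der_zP-P\,\der_z\tilde P)-\kappa P\tilde P .
\]
The right-hand side is a polynomial in $z$, which is negligible on $|z|=1$ by \eqref{F}. Its coefficients are therefore negligible. That is, for each fixed $k$,
\begin{equation}\label{coef}
\sum_{i+i'=k-1}(i-i')P_i\tilde P_{i'}-\kappa\sum_{i+i'=k}P_i\tilde P_{i'}\quad\text{is negligible in }\mathcal U' .
\end{equation}
By the last assertion of Proposition \ref{lip}, there are indices $l,l'$ and a closed real ball $U_1\subset\mathcal U$ on which $b_{l,\infty}$ and $\tilde b_{l',\infty}$ do not vanish. Thus $|P_l|\geq cN^{-l}$ and $|\tilde P_{l'}|\geq cN^{-l'}$ on $U_1$, and both lower bounds are $\ep_m^{o(1)}$.

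Suppose that $h_m$ is not negligible on $U_1$. Along a subsequence there are points $x_m\in U_1$ with $|h_m(x_m)|=\ep_m^{o(1)}$. Let $j\leq l$ be the first index for which $P_j(x_m)$ is not negligible, and pass to a subsequence on which $|P_j(x_m)|=\ep_m^{o(1)}$. Then choose $j'\leq l'$ for $\tilde P$ in the same way.

Evaluate \eqref{coef} at $x_m$, with $k=j+j'$. Every product except $\kappa P_j\tilde P_{j'}$ has $i<j$ or $i'<j'$, and is negligible. So $\kappa P_j\tilde P_{j'}$ is negligible too. This is impossible, because each of its three factors has modulus $\ep_m^{o(1)}$.

Hence $h_m$ is negligible on $U_1$ and, by \eqref{ac}, near $0$. The function $\ph-\ph^r_m$ vanishes on $\Gamma_m$ and equals $-h_m$ on $\tilde\Gamma_m$. Near $0$ its derivative in $x_n$ is close to $2$. Thus $|\psi_m-\tilde\psi_m|\leq C\sup|h_m|$ near $0$, which proves (a).

\emph{Step 4: proof of (b).} Now $F=P-\tilde P$. By \eqref{F} and Cauchy's estimates there is $\alpha_1>0$ such that, in a complex neighborhood of $0$,
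\[
|b_j-\tilde b_j|\leq C\ep_m^{\alpha_1}(HN)^j\qquad\text{for all }j\leq N.
\]
Using Lemma \ref{symbols} for $j>N$, we obtain
\[
|\mathbf b-\tilde{\mathbf b}|\leq C\ep_m^{\alpha_1}e^{HN|t|}+C2^{-N}\qquad\text{for }|t|<\frac1{2M}.
\]
By the choice of $N$, this is negligible for $t$ in a small fixed disc. Proposition \ref{lip} now gives (b).
\end{proof}

\section{H\"older stability: proof of Theorem \ref{main}}\label{s6}
Suppose that the theorem is false. Then there are $\gamma_m,\tg_m\in\mathfrak A$ such that
\[
\mathbf d_m:=\mathbf d(\gamma_m,\tg_m)>m\,\|\Lambda^\Sigma_{\gamma_m}-\Lambda^\Sigma_{\tg_m}\|_\star^{1/m}.
\]
Since $\mathbf d_m$ is bounded, the numbers $\ep_m=(\mathbf d_m/m)^m$ satisfy \eqref{eps}. No subsequence of $\mathbf d_m=m\ep_m^{1/m}$ is negligible. We pass to a subsequence as in Lemma \ref{limit}, along which either \eqref{vis} always holds, or $\gamma_m$ and $\tg_m$ always have the same cells.

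We claim that $\mathcal W=\mathcal R$. Since $\mathcal R$ is connected, it is enough to show that $\gamma_m-\tg_m$ is negligible in $L^1$ near every $p\in\mathcal R\cap\overline{\mathcal W}$.

If $p\notin S\cup\Sigma$, both conductivities converge analytically near $p$, and we apply \eqref{ac}. Otherwise $p$ is a regular point of $S$ or a point of $\Sigma\cap B_0$. In a small ball centered at $p$, one side of the limit hypersurface meets $\mathcal W$. By \eqref{ac}, this side is contained in $\mathcal W$. We take it as $B^+$ in Proposition \ref{cross}, and distinguish three cases.

\emph{Case 1: $p\in\Sigma$, or the cells are the same.} Then $\psi_m=\tilde\psi_m$, and part (b) applies.

\emph{Case 2: \eqref{vis} holds and $p\in J\cap\tilde J$.} Letting $m\to\infty$ in \eqref{vis}, we get $\gamma_\infty^+\not\equiv\gamma_\infty^-$ and $\tg_\infty^+\not\equiv\tg_\infty^-$. We apply part (a) and then part (b).

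\emph{Case 3: \eqref{vis} holds and $p$ belongs to only one of $J$ and $\tilde J$,} say to $J$. We represent $\tg_m$ by a configuration with $\tilde\psi_m=\psi_m$ and $\tg_m^-=\tg_m^+$. Part (b) gives $\gamma_\infty^-=\tg_\infty^-=\tg_\infty^+=\gamma_\infty^+$, contrary to \eqref{vis}. So this case does not occur.

In Cases 1 and 2 the differences $\psi_m-\tilde\psi_m$ and $\gamma_m^\pm-\tg_m^\pm$ are negligible near $p$. Hence $\gamma_m-\tg_m$ is negligible in $L^1$ near $p$, and the claim is proved.

The discussion above now applies to every regular point of $S$. Each such point lies in $J\cap\tilde J$, and $\psi_m-\tilde\psi_m$ is negligible near it. By Lemma \ref{regular}, regular points are dense in $S$. Hence $J=\tilde J$. The limit cells are the connected components of $\om\setminus J$, so the two limit partitions coincide.

Let $D$ be a limit cell, and let $D_m,\tilde D_m$ be the cells which converge to it. By Proposition \ref{faces}, $|D_m\triangle\tilde D_m|$ and $d_H(\der D_m,\der\tilde D_m)$ are negligible. The difference of the corresponding analytic pieces is holomorphic and bounded in the complex $r_0/2$-neighborhood of $D$, which is connected. It is negligible in $L^1$ of a ball in $D\subset\mathcal W$. By \eqref{ac}, it is negligible in a neighborhood of $\overline D$.

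Thus $\mathbf d_m$ is negligible. This contradiction proves the theorem.\qed

\appendix
\section{Bounds for the amplitudes and optimality of the estimate}
\begin{proof}[Proof of Lemma \ref{symbols}]
Consider one of the three amplitudes $(w_j)$, with phase $\phi$. Use holomorphic coordinates $y$ in which $y'=x'$ on its initial hypersurface, and $y_n$ is the complex time along the flow of $2\nabla\phi$ starting from this hypersurface. These coordinates and their inverses are uniformly bounded. In them $T=e^{-p}\der_{y_n}e^{p}$, with $p$ holomorphic and uniformly bounded.

For a small fixed $R\leq1$ let $d=R-\sum_i|y_i|$ and $\|w\|_k=\sup_{d>0}d^k|w|$. Cauchy's estimate on discs of radius $d/(k+1)$, and integration along a segment, give
\[
\|\der_{y_i}w\|_{k+1}\leq e(k+1)\|w\|_k\quad(k\geq0),\qquad\Big\|\int_0^{y_n}w\Big\|_k\leq\frac1k\|w\|_{k+1}\quad(k\geq1).
\]
Moreover $\|w(y',0)\|_k\leq\|w\|_k$ and $\|w\|_{k+1}\leq\|w\|_k$. For $j\geq1$ it follows that $\|Lw_{j-1}\|_{j+1}\leq Cj(j+1)\|w_{j-1}\|_{j-1}$. Integrating \eqref{transport}, we get
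\begin{equation}\label{rec}
\|w_j\|_j\leq C\|w_j(y',0)\|_j+Cj\|w_{j-1}\|_{j-1}.
\end{equation}
For the incident amplitude the first term on the right vanishes. Hence $|a_j|+|\nabla a_j|\leq C_1^{j+1}j!$ in a fixed neighborhood of $0$.

Now take a smaller $R$, and let $\beta_j=\|b_j\|_j+\|c_j\|_j$, each norm being computed in the coordinates of its own amplitude. The two coordinate systems agree on $\Gamma_m$. By \eqref{trans}, the values of $b_j$ and $c_j$ on $\Gamma_m$ are combinations, with bounded coefficients, of $a_j$ and of the first derivatives of $a_{j-1}$, $b_{j-1}$ and $c_{j-1}$. So \eqref{rec} gives
\[
\beta_0\leq C,\qquad\beta_j\leq Cj\beta_{j-1}+CC_1^{j+1}j!,
\]
and $\beta_j\leq C_2^{j+1}j!$ by induction. Since $\psi_m(0)\to0$, the sets $\{d>R/2\}$ contain a fixed complex ball centered at $x=0$. This proves the bounds.

By Montel's theorem, every subsequence of the amplitudes has a further subsequence which converges for each $j$. The limit solves \eqref{transport} and \eqref{trans} with $m=\infty$, and these equations have a unique solution. This proves the convergence, in a slightly smaller ball.
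\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
We use a dimension count in the spirit of \cite{Man}. Let $\mathcal P_k$ be the set of real polynomials $p$ of degree at most $k$ with $\max_{[0,1]}|p|=1$. It is the unit sphere of a normed space of dimension $k+1$. By Bernstein's inequality there is an absolute constant $A>1$ such that $|p(z)|\leq A^k$ for $p\in\mathcal P_k$ and $|z|\leq4$. For $0<\varrho\leq1/2$ let
\[
\gamma_p=3+A^{-k}p(x\cdot x/\varrho^2)\ \text{ in }B_\varrho(0),\qquad\gamma_p=1\ \text{ elsewhere}.
\]
These conductivities belong to $\mathfrak A$ and satisfy \eqref{vis}, with a priori data depending only on $n$ and $\varrho$.

Their Dirichlet-to-Neumann maps act on spherical harmonics of degree $l$ as multiplication by numbers $\lambda_l(p)$, which are continuous in $p$. Since $1\leq\gamma_p\leq4$, Dirichlet's principle gives
\[
0\leq\lambda_l(p)-l\leq3l\varrho^{2l+n-2}.
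\]
By the Borsuk--Ulam theorem there is $p\in\mathcal P_k$ such that $\lambda_l(p)=\lambda_l(-p)$ for $1\leq l\leq k$. For this $p$,
\[
\|\Lambda^\Sigma_{\gamma_p}-\Lambda^\Sigma_{\gamma_{-p}}\|_\star\leq C\varrho^{2k},\qquad\text{while}\qquad\mathbf d(\gamma_p,\gamma_{-p})=2A^{-k}
\]
for large $k$. Letting $k\to\infty$, we see that \eqref{est} requires $\alpha\leq\log A/(2|\log\varrho|)$. This fails when $\varrho$ is small enough.
\end{proof}

\end{document}
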